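\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T2A,OT1]{fontenc}
\DeclareSymbolFont{cyrillic}{T2A}{cmr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrillic}{216}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Qbar}{\overline{\mathbf{Q}}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\End}{End}
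\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Nonvanishing of cyclotomic $p$-adic heights on CM abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a CM abelian variety over a number field and let $p$ be any prime. We prove that the cyclotomic $p$-adic height of every non-torsion algebraic point of $A$ is transcendental. The same holds in each isotypic component of the Mordell--Weil group for the endomorphisms and the Galois group. This settles the nonvanishing form of Schneider's conjecture for all CM abelian varieties, and gives non-degeneracy on every component of multiplicity one. The result was known for CM elliptic curves by Bertrand, and for generic anticyclotomic twists, under further hypotheses, by Burungale--Disegni. We deduce it from a comparison theorem: every $\Qbar$-linear relation among the $p$-adic heights of algebraic points of $A$ also holds among their N\'eron--Tate heights.
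\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety over a number field $k$, with dual $A^\vee$. The N\'eron--Tate pairing $\langle\,,\,\rangle_\infty$ on $A(\kbar)\times A^\vee(\kbar)$ is non-degenerate because the canonical height is positive. Its $p$-adic counterpart $\langle\,,\,\rangle_p$, due to Schneider \cite{Sch82} and Mazur--Tate \cite{MT}, supplies the regulator in the $p$-adic Birch--Swinnerton-Dyer conjecture. Here positivity has no meaning, and even for an elliptic curve over $\Q$ of rank one it is not known in general that the pairing is nonzero.

Suppose that $A$ is CM, by which we mean that each simple factor $B$ of $A_{\kbar}$ has endomorphism algebra a field of degree $2\dim B$. In this paper we show that archimedean positivity can then be carried over to the $p$-adic side. For all $P\in A(\kbar)\otimes\Qbar$ and $Q\in A^\vee(\kbar)\otimes\Qbar$ we prove that
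\[
\langle P,Q\rangle_\infty\neq 0\quad\Longrightarrow\quad\langle P,Q\rangle_p\notin\Qbar.
\]
No condition is imposed on $k$, on $p$, or on the reduction of $A$. Throughout, $\Qbar$ is embedded in $\CC$ and in $\Qbar_p\subset\CC_p$ for every prime $p$.

\subsection{Schneider's conjecture}\label{subsec:conj}

A $p$-adic height depends on two choices. The first is a complement to the Hodge filtration at each prime above $p$. For a CM abelian variety we take the unique complement stable under all endomorphisms. At ordinary primes this gives the canonical height of Schneider and Mazur--Tate (see Remark~\ref{rem:compare}).

The second is a \emph{$p$-adic logarithm} of $k$, that is, a continuous homomorphism $\ell$ from $\mathbf{A}_k^\times/k^\times$ to the additive group of a finite extension of $\Q_p$. There are unique $c_\tau\in\Qbar_p$, indexed by the embeddings $\tau:k\to\Qbar$, with
\[
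\ell(u)=\sum_\tau c_\tau\log_p\tau(u)\quad\textrm{for all $u\in(\cO_k\otimes\Z_p)^\times$}.
\]
We call $\ell$ \emph{algebraic} if all $c_\tau$ lie in $\Qbar$, and we put $m(\ell)=[k:\Q]^{-1}\sum_\tau c_\tau$. The resulting height is written $\langle\,,\,\rangle_\ell$ and is extended linearly in the coefficients. The \emph{cyclotomic} logarithm has $c_\tau=1$ for all $\tau$, and its height is $\langle\,,\,\rangle_p$.

\begin{conj}[Schneider \cite{Sch85}]
If $A$ has good ordinary reduction above $p$, then $\langle\,,\,\rangle_p$ is non-degenerate on $(A(k')\otimes\Q_p)\times(A^\vee(k')\otimes\Q_p)$ for every finite extension $k'/k$.
\end{conj}

Take $k'/k$ Galois, and let $R$ be the algebra of operators on $A(k')\otimes\Q$ generated by $\End(A_{k'})$ and $\Gal(k'/k)$. It is stable under adjoints for the N\'eron--Tate height attached to a polarisation, hence semisimple. By the \emph{components} of $A(k')$ we mean the nonzero isotypic components of the $R\otimes\Qbar_p$-module $A(k')\otimes\Qbar_p$. The conjecture predicts in particular that no component lies in the kernel of the pairing. This nonvanishing statement is the one studied in \cite{BD}.

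Bertrand \cite{Ber82,Ber84} proved the nonvanishing of $p$-adic heights on CM elliptic curves by transcendence methods. For CM abelian varieties of higher dimension, the best result known to us is that of Burungale--Disegni \cite[Thm.~1.1]{BD}, whose proof is automorphic. They treat a simple, potentially ordinary CM abelian variety over a CM field $E$ which is self-dual with root number $-1$. Assuming that $E$ is ramified over its maximal totally real subfield $F$ and that $p\nmid 2D_Fh_E^-$, they prove nonvanishing on the $\chi$-component for finite order characters $\chi$ of a $p$-adic anticyclotomic tower, outside a set that is not Zariski dense. Our first theorem has none of these hypotheses and no exceptional set.

\begin{thmintro}\label{thm:A}
Let $A/k$ be a CM abelian variety with a polarisation $\phi:A\to A^\vee$, and let $p$ be any prime. Let $\ell$ be an algebraic $p$-adic logarithm of $k$ with $m(\ell)\neq0$, for instance the cyclotomic one.
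\begin{itemize}
\item[(i)] For every nonzero $P\in A(\kbar)\otimes\Qbar$, the number $\langle P,\phi\overline{P}\rangle_\ell$ is transcendental. Here the bar is complex conjugation on the coefficients.
\item[(ii)] Let $k'/k$ be a finite Galois extension. No component of $A(k')$ lies in the left kernel of
\[
\langle\,,\,\rangle_\ell:(A(k')\otimes\Qbar_p)\times(A^\vee(k')\otimes\Qbar_p)\to\Qbar_p.
\]
\item[(iii)] This kernel meets every component of multiplicity one trivially. If all components have multiplicity one, the pairing is non-degenerate.
\end{itemize}
\end{thmintro}

For example, the cyclotomic $p$-adic regulator of $A/k$ is nonzero whenever $A(k)\otimes\Q$ has dimension one over a subfield of $\End(A)\otimes\Q$.

\begin{rem}
We do not prove non-degeneracy on components of multiplicity at least two. That would require excluding polynomial relations among heights, and our method excludes only linear ones. The hypothesis $m(\ell)\neq0$ is needed: the anticyclotomic height of an imaginary quadratic field vanishes on points defined over $\Q$.
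\end{rem}

\subsection{Comparison with the N\'eron--Tate height}

We regard each height as a $\Qbar$-linear form $\xi\mapsto\langle\xi\rangle$ on $A(\kbar)\otimes A^\vee(\kbar)\otimes\Qbar$. Theorem~\ref{thm:A} is a consequence of the next result.

\begin{thmintro}\label{thm:B}
Let $A$ and $\ell$ be as in Theorem~\ref{thm:A}, and let $\xi\in A(\kbar)\otimes A^\vee(\kbar)\otimes\Qbar$. Then
\[
\langle\xi\rangle_\ell\in\Qbar\quad\Longrightarrow\quad\langle\xi\rangle_\ell=0\;\textrm{ and }\;\langle\xi\rangle_\infty=0.
\]
Moreover, if the cyclotomic height $\langle\xi\rangle_p$ vanishes for one prime $p$, then it vanishes for all primes.
\end{thmintro}

A local height at $p$ is in general the sum of an integral of the third kind and of \emph{products} of abelian integrals. The products are out of reach of the theory of linear forms in logarithms. That complex multiplication removes this obstacle is Bertrand's idea in the elliptic case, and we carry it out in general as follows.

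A central idempotent $e$ acts as $0$ on $\Lie A$ and as $1$ on $\Lie A^\vee$, and it splits the local height into two summands. The $e$-part is a coordinate of a logarithm on an extension of $A$ by a torus. The $(1-e)$-part is a coordinate of a logarithm on an extension of $A^\vee$ by the same torus. Summing over the embeddings of the base field gives
\[
\langle\xi\rangle_\ell=\omega(\Log_p\gamma),
\]
where $\gamma$ is an algebraic point and $\omega$ an algebraic invariant differential on a single semi-abelian variety.

The \emph{same} pair $(\gamma,\omega)$ computes $m(\ell)\langle\xi\rangle_\infty$ when $\Log_p$ is replaced by the archimedean map that generalises $\log|\cdot|$. If $\langle\xi\rangle_\ell$ is algebraic, the $p$-adic analytic subgroup theorem forces $\omega$ to vanish on the algebraic subgroup generated by $\gamma$, and then both heights vanish. There is no need to determine this subgroup.

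The argument is in the tradition of Brumer's work on Leopoldt's conjecture \cite{Bru}. The $p$-adic analytic subgroup theorem was recently applied by Burungale--Skinner--Wan \cite{BSW} to the nonvanishing of eigencomponents of abelian logarithms.

\subsection{Application to $p$-adic $L$-functions}

Let $F$ be a totally real field and let $A/F$ be a simple abelian variety parametrised by a Shimura curve, in the sense of \cite{YZZ}. Fix an embedding of the field $\End(A)\otimes\Q$ in $\Qbar$, and let $\omega_A$ be the central character. Let $E/F$ be a CM extension in which all primes above $p$ split. Let $\chi$ be a finite order Hecke character of $E$ with $\chi\vert_{\mathbf{A}_F^\times}\cdot\omega_A=1$, and suppose that $L(s,A,\chi)$ has sign $-1$.

When $A$ has potentially good ordinary reduction above $p$, we write $L_p(s,A,\chi)$ for the restriction of the $p$-adic Rankin--Selberg $L$-function of \cite[Thm.~A]{Dis} to the cyclotomic line through $\chi$, with $s=1$ corresponding to $\chi$.

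\begin{thmintro}\label{thm:C}
In this setting, suppose that $A$ is CM and potentially ordinary above $p$. Then
\[
\ord_{s=1}L(s,A,\chi)=1\quad\Longrightarrow\quad\ord_{s=1}L_p(s,A,\chi)=1.
\]
\end{thmintro}

\begin{proof}
Interpolation gives $L_p(1,A,\chi)=0$. The Gross--Zagier formula \cite[Thm.~1.2]{YZZ} provides parametrisations $f_1,f_2$ of $A,A^\vee$ for which the tensor of Heegner points $\xi=P(f_1,\chi)\otimes P^\vee(f_2,\chi^{-1})$ has $\langle\xi\rangle_\infty$ equal to a nonzero multiple of $L'(1,A,\chi)$. Hence $\langle\xi\rangle_p\neq0$ by Theorem~\ref{thm:B}. Since $A$ has potentially good reduction, $\chi$ is not exceptional, and the $p$-adic Gross--Zagier formula \cite[Thm.~B]{Dis} shows that $\langle\xi\rangle_p$ is a multiple of $L_p'(1,A,\chi)$.
\end{proof}

On the algebraic side no modularity is required.

\begin{thmintro}\label{thm:D}
Let $A/k$ be a CM abelian variety with good ordinary reduction above an odd prime $p$, and let $k'/k$ be a finite Galois extension. Suppose that all components of $A(k')$ have multiplicity one and that $\Sha(A/k')[p^\infty]$ is finite. Then the dual $p^\infty$-Selmer group of $A$ over the cyclotomic $\Z_p$-extension of $k'$ is torsion over the Iwasawa algebra. Its characteristic power series vanishes at the trivial character to order exactly $\rank_\Z A(k')$.
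\end{thmintro}

\begin{proof}
Schneider \cite{Sch85} proves these conclusions for any abelian variety with good ordinary reduction above $p$, provided that $\Sha(A/k')[p^\infty]$ is finite and $\langle\,,\,\rangle_p$ is non-degenerate over $k'$. The last condition holds by Theorem~\ref{thm:A}(iii).
\end{proof}

\section{Height pairings}

This section describes the archimedean and $p$-adic heights in parallel, in the language of biextensions \cite{MT}.

\subsection{Logarithms on commutative groups}\label{subsec:log}

For a commutative algebraic group $G/\CC_p$, let $G(\CC_p)_f$ be the group of points $x$ such that $n_ix\to0$ for some increasing sequence of positive integers $n_i$. The logarithm
\[
\Log_p:G(\CC_p)_f\to\Lie G
\]
is a homomorphism, functorial in $G$, whose kernel is the torsion subgroup (see \cite[\S3.1]{FP}). Suppose that $G$ comes from a semi-abelian scheme over $\cO_L$, with $L/\Q_p$ finite. Then the compact group $G(\cO_L)$ lies in $G(\CC_p)_f$. Every locally $L$-analytic homomorphism from $G(\cO_L)$ to a finite-dimensional $L$-vector space is the composite of $\Log_p$ with an $L$-linear map, namely its differential.

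Now let $G/\CC$ be a semi-abelian variety with maximal torus $T$. The real span of the period lattice maps onto the unique maximal compact subgroup $G^c$ of $G(\CC)$, and $G(\CC)/G^c=T(\CC)/T^c$. Using $\log|\cdot|$ we identify this quotient with $X_*(T)\otimes\R$, and obtain
\[
\Log_\infty:G(\CC)\to X_*(T)\otimes\R\subset\Lie T\subset\Lie G.
\]
This is the unique continuous homomorphism to $X_*(T)\otimes\R$ extending $\log|\cdot|$ on $T(\CC)$. Homomorphisms respect maximal tori and maximal compact subgroups, so $\Log_\infty$ is functorial in $G$.

\subsection{Splittings of the Poincar\'e biextension}\label{subsec:split}

Let $A$ be an abelian scheme and let $\cP$ be the Poincar\'e $\Gm$-torsor on $A\times A^\vee$, with fibres $\cP_{P,Q}$. It has two partial group laws
\[
+_1:\cP_{P,Q}\times\cP_{P',Q}\to\cP_{P+P',Q},\qquad +_2:\cP_{P,Q}\times\cP_{P,Q'}\to\cP_{P,Q+Q'}.
\]
Under $+_1$, the restriction $\cP_Q$ of $\cP$ to $A\times\{Q\}$ is an extension of $A$ by $\Gm$. For $a\in\End(A)$ there is a canonical isomorphism of biextensions
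\[
\theta_a:\cP_{aP,Q}\xrightarrow{\sim}\cP_{P,a^\vee Q}.
\]
For $y\in\cP_{aP,Q}$ and $y'\in\cP_{bP,Q}$ we have
\begin{equation}\label{eq:theta}
\theta_{a+b}(y+_1y')=\theta_a(y)+_2\theta_b(y').
\end{equation}
Indeed, both sides define isomorphisms between the same two rigidified $\Gm$-torsors on $A\times A^\vee$, and such an isomorphism is unique.

Apart from potentially good reduction, the next lemma is all that we use about complex multiplication.

\begin{lem}\label{lem:e}
Let $A$ be a CM abelian variety over a field $L$ of characteristic zero, with all its endomorphisms defined over $L$. Let $O$ be the centre of $\End(A)$, acting on $A^\vee$ by $a\mapsto a^\vee$. There is an idempotent $e\in O\otimes L$ which acts as $0$ on $\Lie A$ and as $1$ on $\Lie A^\vee$.
\end{lem}

\begin{proof}
The algebra $O\otimes\Q$ is the product of the fields $M=\End(B)\otimes\Q$, where $B$ runs over the simple factors of $A$ up to isogeny. So it suffices to treat $B$. The middle term of the Hodge sequence
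\[
0\to(\Lie B)^*\to H^1_{\rm dR}(B/L)\to\Lie B^\vee\to0
\]
is free of rank one over $M\otimes L$, which is a product of fields. Take for $e$ the idempotent generating the annihilator of the first term.
\end{proof}

\begin{defn}
Let $L/\Q_p$ be finite and let $A/\cO_L$ be an abelian scheme. An \emph{analytic splitting} is a locally $L$-analytic map $s:\cP(\cO_L)\to L$ which is additive for $+_1$ and $+_2$ and satisfies $s(ux)=\log_pu+s(x)$ for $u\in\cO_L^\times$. It is \emph{equivariant} if $s\circ\theta_a=s$ for all $a\in\End(A)$.
\end{defn}

\begin{prop}\label{prop:split}
Suppose that $A_L$ is CM, with all its endomorphisms defined over $L$. Then there is a unique equivariant analytic splitting $s_p$. It is compatible with finite extensions of $L$.
\end{prop}

\begin{proof}
We recall the splitting attached to a complement $W$ of $H^0(A_L,\Omega^1)$ in $H^1_{\rm dR}(A_L/L)$ (see \cite{Zar,Col,IW}). Let $A^\natural$ be the universal vector extension of $A_L^\vee$. Its points are the pairs $(Q,\eta)$, where $\eta$ is an invariant differential on $\cP_Q$ restricting to $dt/t$ on $\Gm$, and its Lie algebra is $H^1_{\rm dR}(A_L/L)$ \cite{MM}. For each $Q\in A^\vee(L)$ there is a unique $\eta_Q$ with $\Log_p(Q,\eta_Q)\in W$. The map $Q\mapsto(Q,\eta_Q)$ is an analytic homomorphism, and
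\[
s_W(x)=\eta_Q(\Log_px),\qquad x\in\cP_Q(\cO_L),
\]
is an analytic splitting.

Take $W=eH^1_{\rm dR}(A_L/L)$. It is a complement by Lemma~\ref{lem:e}, and it is stable under $\End(A)$ because $e$ is central. Pull-back of extensions by $a\in\End(A)$ is an endomorphism of $A^\natural$ inducing $a^*$ on the Lie algebra. It therefore takes $(Q,\eta_Q)$ to $(a^\vee Q,\eta_{a^\vee Q})$, which says that $s_W\circ\theta_a=s_W$.

Two analytic splittings differ by a biadditive analytic function on $A(L)\times A^\vee(L)$. Such a function has the form $b(\Log_pP,\Log_pQ)$ with $b$ an $L$-bilinear form. If both splittings are equivariant, then $b(au,v)=b(u,a^\vee v)$ for $a\in O$, and so
\[
b(u,v)=b(u,ev)=b(eu,v)=0.
\]
This proves uniqueness. The construction of $s_W$ commutes with extension of $L$.
\end{proof}

\begin{rem}\label{rem:compare}
Suppose that $A$ is ordinary. The formal completion of $\cP$ at the origin then has a unique trivialisation as a biextension. The canonical splittings of Mazur--Tate are obtained by composing this trivialisation with a logarithm and extending by biadditivity, and they give Schneider's height \cite[\S1]{MT}. For the logarithm $\log_p$ the resulting splitting is analytic. It is equivariant because the formal trivialisation is unique. Hence it equals $s_p$.
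\end{rem}

For a complex abelian variety there is a unique continuous map $s_\infty:\cP(\CC)\to\R$ which is additive for $+_1$ and $+_2$ and satisfies $s_\infty(ux)=\log|u|+s_\infty(x)$ \cite[\S1]{MT}. It is the logarithm of the canonical metric. Uniqueness holds for any biextension of complex abelian varieties, since a continuous real biadditive function on compact groups is zero. It follows that $s_\infty\circ\theta_a=s_\infty$, and that $s_\infty$ is unchanged when the variety and the point are replaced by their complex conjugates.

\subsection{Global heights}\label{subsec:global}

Let $A/k$ be a CM abelian variety and let $\ell$ be a $p$-adic logarithm of $k$. For a finite extension $k'/k$ and $\tau:k'\to\Qbar$ put $c_\tau=c_{\tau\vert_k}$. These are the coefficients of $\ell\circ N_{k'/k}$, and their mean is again $m(\ell)$. By continuity, $\ell\circ N_{k'/k}$ vanishes at the infinite places and on the local units away from $p$. Therefore
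\begin{equation}\label{eq:units}
\sum_{\tau:k'\to\Qbar}c_\tau\log_p\tau(u)=0\quad\textrm{for all $u\in\cO_{k'}^\times$}.
\end{equation}

Let $P\in A(\kbar)$ and $Q\in A^\vee(\kbar)$. Choose $k'$ over which $P$, $Q$ and all endomorphisms of $A$ are defined, and over which $A$ has good reduction everywhere \cite{ST}. We keep the notation $A$ and $\cP$ for the models over $\cO_{k'}$. Every ideal becomes principal in a finite extension, so after enlarging $k'$ we can find $x\in\cP(\cO_{k'})$ above $(P,Q)$. Each conjugate $x^\tau$ is both a $p$-adically integral point and a complex point of the Poincar\'e torsor of $A^\tau$.

\begin{defn}\label{def:height}
The $p$-adic and archimedean heights of $(P,Q)$ are
\[
\langle P,Q\rangle_\ell=\frac{-1}{[k':\Q]}\sum_{\tau:k'\to\Qbar}c_\tau\,s_p(x^\tau),\qquad
\langle P,Q\rangle_\infty=\frac{-1}{[k':\Q]}\sum_{\tau:k'\to\Qbar}s_\infty(x^\tau).
\]
\end{defn}

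By \eqref{eq:units} and the product formula, these are independent of $x$ and $k'$. Up to a nonzero rational normalising factor they are the usual sums of local heights, because the local terms at all other finite places vanish on the integral point $x$. Both pairings are biadditive and $\Gal(\kbar/k)$-invariant, and both satisfy
\begin{equation}\label{eq:adjoint}
\langle aP,Q\rangle=\langle P,a^\vee Q\rangle\quad\textrm{for all $a\in\End(A_{\kbar})$}.
\end{equation}

\section{Linearisation of the local heights}\label{sec:linear}

Our aim here is to write $s_p$ and $s_\infty$ as values of one algebraic linear form on logarithms. We keep $A$, $P$, $Q$ and $k'$ as in \S\ref{subsec:global}, and take $O$ and $e\in O\otimes k'$ from Lemma~\ref{lem:e}.

\subsection{Two semi-abelian schemes}

Let $T=\Hom(O,\Gm)$ be the split torus over $\cO_{k'}$ with character group $O$. The ring $O$ acts on $T$ by $(bt)(a)=t(ab)$. We write $\Lie T=\Hom(O,k')$ for the Lie algebra of the generic fibre, and $\varepsilon:\Lie T\to k'$ for evaluation at $1\in O$.

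Let $G$ be the group scheme whose points above $X\in A$ are the families
\[
\mathbf{x}=(x_a)_{a\in O},\qquad x_a\in\cP_{X,a^\vee Q},\qquad x_{a+b}=x_a+_2x_b,
\]
with group law $+_1$. It is the fibre product over $A$ of the $\cP_{a^\vee Q}$, for $a$ in a $\Z$-basis of $O$. Symmetrically, let $G'$ be the group scheme whose points above $Y\in A^\vee$ are the families
\[
\mathbf{y}=(y_a)_{a\in O},\qquad y_a\in\cP_{aP,Y},\qquad y_{a+b}=y_a+_1y_b,
\]
with group law $+_2$. There are exact sequences
\begin{equation}\label{eq:ext}
0\to T\to G\to A\to0,\qquad 0\to T\to G'\to A^\vee\to0.
\end{equation}

\begin{lem}\label{lem:action}
The formulas $(b\mathbf{x})_a=\theta_b^{-1}(x_{ab})$ and $(b\mathbf{y})_a=\theta_b(y_{ab})$ define actions of the ring $O$ on $G$ and $G'$ for which the sequences \eqref{eq:ext} are equivariant. Moreover,
\[
e\Lie G\subset\Lie T,\qquad(1-e)\Lie G'\subset\Lie T.
\]
\end{lem}

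\begin{proof}
Since $\theta_b$ respects both partial group laws, the first formula defines an endomorphism of $G$. It induces $b$ on $T$ and on $A$. As $\Hom(A,T)=0$, an endomorphism of $G$ is determined by its effect on $T$ and $A$, so we obtain a ring homomorphism $O\to\End(G)$. The same argument applies to $G'$. The inclusions hold because $e$ kills $\Lie A$ and $1-e$ kills $\Lie A^\vee$.
\end{proof}

We can therefore define a $k'$-linear form on $\Lie(G\times G')$ by
\begin{equation}\label{eq:omega}
\omega_{P,Q}(v,v')=\varepsilon(ev)+\varepsilon((1-e)v').
\end{equation}

The fibre of $G$ above $P$ is a $T$-torsor over $\cO_{k'}$. After enlarging $k'$ it has a point $\mathbf{x}\in G(\cO_{k'})$. Put $y_a=\theta_a^{-1}(x_a)\in\cP_{aP,Q}$. By \eqref{eq:theta}, the family $\mathbf{y}=(y_a)$ is a point of $G'(\cO_{k'})$ above $Q$. We set
\[
\gamma_{P,Q}=(\mathbf{x},\mathbf{y})\in(G\times G')(\cO_{k'}).
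\]
The member $x_1$ of $\mathbf{x}$ is an integral point of $\cP$ above $(P,Q)$, so it may be used in Definition~\ref{def:height}.

\subsection{Proof of the linearisation}

\begin{prop}\label{prop:linear}
For every embedding $\tau:k'\to\Qbar$ and every place $w$ of $\Q$, finite or infinite, we have
\[
s_w(x_1^\tau)=\omega_{P,Q}^\tau\bigl(\Log_w\gamma_{P,Q}^\tau\bigr).
\]
\end{prop}

\begin{proof}
We base change along $\tau$ and drop it from the notation.

First let $w=p$, and let $L/\Q_p$ be a finite extension containing $\tau(k')$. Define maps
\[
S:G(\cO_L)\to\Hom(O,L)=\Lie T_L,\qquad S':G'(\cO_L)\to\Lie T_L
\]
by sending a family $(z_a)$ to the function $a\mapsto s_p(z_a)$. As $s_p$ is an analytic splitting, $S$ and $S'$ are analytic homomorphisms which restrict to $\Log_p$ on $T(\cO_L)$. As $s_p$ is equivariant, they are $O$-linear, and $S(\mathbf{x})=S'(\mathbf{y})$. Call this common value $t$, so that $\varepsilon(t)=s_p(x_1)$.

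By \S\ref{subsec:log} we have $S=\rho\circ\Log_p$, where $\rho:\Lie G_L\to\Lie T_L$ is $O\otimes L$-linear and is the identity on $\Lie T_L$. Lemma~\ref{lem:action} shows that $e\Log_p\mathbf{x}$ lies in $\Lie T_L$. Hence
\[
et=\rho(e\Log_p\mathbf{x})=e\Log_p\mathbf{x}.
\]
The same argument with $S'$ gives $(1-e)t=(1-e)\Log_p\mathbf{y}$. Adding the two identities and applying $\varepsilon$ gives the result.

Now let $w=\infty$. The map sending $(z_a)\in G(\CC)$ to the function $a\mapsto s_\infty(z_a)$ is a continuous homomorphism to $\Hom(O,\R)=X_*(T)\otimes\R$ which extends $\log|\cdot|$ on $T(\CC)$. It is therefore $\Log_\infty$, and the same holds for $G'$. Since $s_\infty\circ\theta_a=s_\infty$, the vectors $\Log_\infty\mathbf{x}$ and $\Log_\infty\mathbf{y}$ are the same element $t$ of $\Lie T_\CC$. By \eqref{eq:omega},
\[
\omega_{P,Q}(t,t)=\varepsilon(t)=s_\infty(x_1).\qedhere
\]
\end{proof}

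\section{Transcendence of $p$-adic heights}

We now combine Proposition~\ref{prop:linear} with the $p$-adic form of W\"ustholz's analytic subgroup theorem \cite{Wus}.

\subsection{The analytic subgroup theorem}

\begin{thm}[Matev, Fuchs--Pham]\label{thm:AST}
Let $\mathcal{G}$ be a commutative algebraic group over $\Qbar$, and let $V\subset\Lie\mathcal{G}$ be a $\Qbar$-subspace. Suppose that $\gamma\in\mathcal{G}(\Qbar)\cap\mathcal{G}(\CC_p)_f$ satisfies
\[
0\neq\Log_p\gamma\in V\otimes_{\Qbar}\CC_p.
\]
Then there is an algebraic subgroup $H\subset\mathcal{G}$, defined over $\Qbar$, with $\gamma\in H(\Qbar)$ and $\Lie H\subset V$.
\end{thm}

\begin{proof}
See \cite[Thm.~2.2]{FP} and \cite[Thm.~1]{Mat}.
\end{proof}

\begin{prop}\label{prop:transfer}
Let $\mathcal{G}/\Qbar$ be a semi-abelian variety, let $\gamma\in\mathcal{G}(\Qbar)\cap\mathcal{G}(\CC_p)_f$, and let $\omega:\Lie\mathcal{G}\to\Qbar$ be a linear form. If $\omega(\Log_p\gamma)\in\Qbar$, then
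\[
\omega(\Log_w\gamma)=0
\]
for $w=\infty$ and for every prime $w$ with $\gamma\in\mathcal{G}(\CC_w)_f$, in particular for $w=p$.
\end{prop}

\begin{proof}
Replacing $\gamma$ by a positive multiple, we may assume that the Zariski closure $H$ of $\Z\gamma$ is connected. It is then a semi-abelian variety. By functoriality each $\Log_w\gamma$ lies in the span of $\Lie H$, so it suffices to show that $\omega$ vanishes on $\Lie H$. We may assume that $H\neq0$, and then $\Log_p\gamma\neq0$.

Put $\beta=\omega(\Log_p\gamma)$. Apply Theorem~\ref{thm:AST} to the point $(\beta,\gamma)$ of $\Ga\times H$ and the subspace
\[
V=\{(\omega(v),v):v\in\Lie H\}.
\]
We obtain an algebraic subgroup containing $(\beta,\gamma)$ whose identity component $H'$ has $\Lie H'\subset V$. The projection $H'\to H$ is surjective, because $\Z\gamma$ is dense in the connected group $H$. Also $\dim H'\leq\dim V=\dim H$. So $H'\to H$ is an isogeny and $\Lie H'=V$. Thus $H'$ is semi-abelian, and its projection to $\Ga$ is zero. This means that $\omega$ vanishes on $\Lie H$.
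\end{proof}

The case of a torus, which is Brumer's theorem \cite{Bru}, constrains the coefficients of an algebraic logarithm. Write $\overline\tau$ for the composite of $\tau$ with complex conjugation.

\begin{lem}\label{lem:mean}
Let $\ell$ be an algebraic $p$-adic logarithm of $k$, and let $k'/k$ be finite. Then $c_\tau+c_{\overline\tau}=2m(\ell)$ for every $\tau:k'\to\Qbar$.
\end{lem}

\begin{proof}
For $u\in\cO_{k'}^\times$, apply Proposition~\ref{prop:transfer} to the point $(\tau(u))_\tau$ of $\prod_\tau\Gm$. From \eqref{eq:units} we get $\sum_\tau c_\tau\log|\tau(u)|=0$. By Dirichlet's unit theorem, the vectors $(\log|\tau(u)|)_\tau$ span the space of all $(t_\tau)$ with $t_\tau=t_{\overline\tau}$ and $\sum_\tau t_\tau=0$. So $c_\tau+c_{\overline\tau}$ is independent of $\tau$, and averaging over $\tau$ gives its value.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

Write $\xi=\sum_i\beta_i\,P_i\otimes Q_i$ with $\beta_i\in\Qbar$. Choose $k'$ large enough for the construction of \S\ref{sec:linear} to apply to every pair $(P_i,Q_i)$. Denote the resulting objects by $G_i$, $G_i'$, $\gamma_i$ and $\omega_i$, and let $z_i\in\cP(\cO_{k'})$ be the resulting point $x_1$ above $(P_i,Q_i)$. With $\tau$ running over the embeddings $k'\to\Qbar$, put
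\[
\mathcal{G}=\prod_{i,\tau}(G_i\times G_i')^\tau,\qquad
\gamma=(\gamma_i^\tau)_{i,\tau},\qquad
\omega=\frac{-1}{[k':\Q]}\sum_{i,\tau}\beta_i\,c_\tau\,\omega_i^\tau.
\]
The form $\omega$ is defined over $\Qbar$ because $\ell$ is algebraic. The point $\gamma$ is integral, so it lies in $\mathcal{G}(\CC_q)_f$ for every prime $q$.

Proposition~\ref{prop:linear} at $w=p$ gives
\begin{equation}\label{eq:p}
\omega(\Log_p\gamma)=\langle\xi\rangle_\ell.
\end{equation}
At $w=\infty$ it gives
\[
\omega(\Log_\infty\gamma)=\frac{-1}{[k':\Q]}\sum_i\beta_i\sum_\tau c_\tau\,s_\infty(z_i^\tau).
\]
Since $s_\infty(z_i^\tau)=s_\infty(z_i^{\overline\tau})$, we may replace $c_\tau$ by $(c_\tau+c_{\overline\tau})/2$ in this sum. Lemma~\ref{lem:mean} then yields
\begin{equation}\label{eq:infty}
\omega(\Log_\infty\gamma)=m(\ell)\,\langle\xi\rangle_\infty.
\end{equation}

Suppose that $\langle\xi\rangle_\ell\in\Qbar$. By Proposition~\ref{prop:transfer}, both \eqref{eq:p} and \eqref{eq:infty} vanish. As $m(\ell)\neq0$, this proves the first assertion.

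For the cyclotomic logarithm all $c_\tau$ equal $1$, so the triple $(\mathcal{G},\gamma,\omega)$ does not depend on $p$. Then $\omega(\Log_q\gamma)=\langle\xi\rangle_q$ for every prime $q$, and the second assertion also follows from Proposition~\ref{prop:transfer}.\qed

\subsection{Proof of Theorem~\ref{thm:A}}

The real symmetric form $(P,P')\mapsto\langle P,\phi P'\rangle_\infty$ is definite on $A(\kbar)\otimes\R$. Hence $\langle P,\phi\overline P\rangle_\infty\neq0$ for every nonzero $P\in A(\kbar)\otimes\CC$. Part (i) now follows from Theorem~\ref{thm:B}, applied to $\xi=P\otimes\phi\overline P$.

Let $N\subset A(k')\otimes\Qbar_p$ be the left kernel of the pairing. By (i), it contains no nonzero vector of $A(k')\otimes\Qbar$. The algebra $R\otimes\Qbar$ is split semisimple, so every component of $A(k')$ is spanned by such vectors. This proves (ii).

By Galois invariance and \eqref{eq:adjoint}, the space $N$ is an $R\otimes\Qbar_p$-submodule. It is therefore the direct sum of its intersections with the components. By (ii), each intersection is a proper submodule of its component. A component of multiplicity one is a simple module, so it meets $N$ trivially. If all components have multiplicity one then $N=0$, and since $A(k')$ and $A^\vee(k')$ have the same rank, the pairing is non-degenerate. This proves (iii).\qed

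\begin{thebibliography}{BSW26}

\bibitem[Ber82]{Ber82}
D.~Bertrand, \emph{Valeurs de fonctions th\^eta et hauteurs $p$-adiques}, S\'eminaire de Th\'eorie des Nombres, Paris 1980--81, Progr. Math. 22, Birkh\"auser, 1982.

\bibitem[Ber84]{Ber84}
D.~Bertrand, \emph{Propri\'et\'es arithm\'etiques de fonctions th\^eta \`a plusieurs variables}, Number Theory, Noordwijkerhout 1983, Lecture Notes in Math. 1068, Springer, 1984, 17--22.

\bibitem[Bru67]{Bru}
A.~Brumer, \emph{On the units of algebraic number fields}, Mathematika \textbf{14} (1967), 121--124.

\bibitem[BD20]{BD}
A.~Burungale and D.~Disegni, \emph{On the non-vanishing of $p$-adic heights on CM abelian varieties, and the arithmetic of Katz $p$-adic $L$-functions}, Ann. Inst. Fourier \textbf{70} (2020); arXiv:1803.09268.

\bibitem[BSW26]{BSW}
A.~Burungale, C.~Skinner and X.~Wan, \emph{A refined non-vanishing of the $p$-adic logarithm of a rational point on an abelian variety}, arXiv:2603.20886.

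\bibitem[Col91]{Col}
R.~Coleman, \emph{The universal vectorial bi-extension and $p$-adic heights}, Invent. Math. \textbf{103} (1991), 631--650.

\bibitem[Dis17]{Dis}
D.~Disegni, \emph{The $p$-adic Gross--Zagier formula on Shimura curves}, Compos. Math. \textbf{153} (2017), 1987--2074.

\bibitem[FP15]{FP}
C.~Fuchs and D.~H.~Pham, \emph{The $p$-adic analytic subgroup theorem revisited}, $p$-Adic Numbers Ultrametric Anal. Appl. \textbf{7} (2015); arXiv:1502.00768.

\bibitem[IW03]{IW}
A.~Iovita and A.~Werner, \emph{$p$-adic height pairings on abelian varieties with semistable ordinary reduction}, J. Reine Angew. Math. \textbf{564} (2003), 181--203.

\bibitem[Mat10]{Mat}
T.~Matev, \emph{The $p$-adic analytic subgroup theorem and applications}, preprint, 2010.

\bibitem[MM74]{MM}
B.~Mazur and W.~Messing, \emph{Universal extensions and one dimensional crystalline cohomology}, Lecture Notes in Math. 370, Springer, 1974.

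\bibitem[MT83]{MT}
B.~Mazur and J.~Tate, \emph{Canonical height pairings via biextensions}, Arithmetic and Geometry, Vol.~I, Progr. Math. 35, Birkh\"auser, 1983, 195--237.

\bibitem[Sch82]{Sch82}
P.~Schneider, \emph{$p$-adic height pairings. I}, Invent. Math. \textbf{69} (1982), 401--409.

\bibitem[Sch85]{Sch85}
P.~Schneider, \emph{$p$-adic height pairings. II}, Invent. Math. \textbf{79} (1985), 329--374.

\bibitem[ST68]{ST}
J.-P.~Serre and J.~Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. (2) \textbf{88} (1968), 492--517.

\bibitem[W\"us89]{Wus}
G.~W\"ustholz, \emph{Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen}, Ann. of Math. (2) \textbf{129} (1989), 501--517.

\bibitem[YZZ13]{YZZ}
X.~Yuan, S.-W.~Zhang and W.~Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Stud. 184, Princeton Univ. Press, 2013.

\bibitem[Zar90]{Zar}
Yu.~G.~Zarhin, \emph{$p$-adic heights on abelian varieties}, S\'eminaire de Th\'eorie des Nombres, Paris 1987--88, Progr. Math. 81, Birkh\"auser, 1990, 317--341.

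\end{thebibliography}

\end{document}
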